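\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, bm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}

\title{Stability of group codes and a nearly quadratic improvement on the Gilbert--Varshamov bound for linear codes of high rate}
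\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a stability theorem for weight enumerators of group codes. Informally, a group code is either close to a repetition code on the cosets of a subgroup, or it has exponentially fewer light words than the classical bound of Piret and Shparlinski allows.

Our main application concerns the Gilbert--Varshamov bound. For every finite field, every $\eps>0$ and every sufficiently small fixed relative distance, we
\begin{itemize}
\item show that \emph{linear} codes of length $n$ exceed this bound by a factor $n^{2-\eps}$, where the best published factor, with or without linearity, has order $n$; and
\item deduce polynomial improvements for distance colorings of the Hamming space and for constant-weight codes of weight $n/2$.
\end{itemize}
The proof multiplies the gain coming from a symmetry group with the gain coming from a well-chosen parity check. To make the two compatible, we use a non-abelian group that acts on the coordinates with orbits of three very different sizes.
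\end{abstract}

\section{Introduction}

An old observation of Piret~\cite{Pir85} and Shparlinski~\cite{Shp86} says that a linear code with a transitive group of symmetries cannot have many light words. Let $G$ be a finite group and let $U\subseteq \F_q^G$ be a \emph{group code}, that is, a subspace invariant under right translation by $G$. Write $W(U,z)=\sum_{x\in U}z^{\wt(x)}$ for its weight enumerator. Averaging over the translates of an information set gives
\begin{equation}\label{eq:piret}
W\big(U,z^{\dim U/|G|}\big)\le \big(1+(q-1)z\big)^{\dim U}\qquad\text{for all }0<z\le 1.
\end{equation}
This inequality is the standard tool for showing that random codes with prescribed symmetry meet the Gilbert--Varshamov bound; see Bazzi and Mitter~\cite{BM06}.

The trouble with~\eqref{eq:piret} is that in such arguments it leaves nothing to spare, and in general it cannot be improved. Indeed, for a subgroup $H\le G$, let $U_H$ be the repetition code consisting of all words that are constant on each right coset $Hg$. Then $\dim U_H=|G|/|H|$, and~\eqref{eq:piret} holds with equality.

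We show that, for small $z$, these are the only near-extremal examples, and that the saving is linear in the distance from them. This lets us attach many short orbits to a random code with symmetry. As a result, we obtain linear codes of high rate that are larger than the Gilbert--Varshamov bound by a factor $n^{2-\eps}$ (Theorem~\ref{thm:main}).

\subsection{A stability theorem for group codes}

We measure closeness of subspaces in the metric
\[
\dist(U,U')=\dim U+\dim U'-2\dim(U\cap U').
\]

\begin{theorem}\label{thm:stability}
Let $G$ be a finite group of order coprime to $q-1$, and let $U\subseteq\F_q^G$ be a group code. Then there are an integer $0\le t\le \frac12\dim U$ and a code $U^*$, equal either to $\{0\}$ or to $U_H$ for some subgroup $H\le G$, such that
\begin{itemize}
\item[\rm (S1)] $\dist(U,U^*)\le 52t$; and
\item[\rm (S2)] for all $0<z\le 1$,
\[
W\big(U,z^{(\dim U-t/2)/|G|}\big)\le \big(1+(q-1)z\big)^{\dim U}\cdot e^{q^2zt}.
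\]
\end{itemize}
\end{theorem}

To compare (S2) with~\eqref{eq:piret}, suppose that we count the words of a small relative weight $\delta$, so that $z$ has order $\delta$. The smaller exponent on the left then saves a factor $\exp(\Omega(t\delta\log(1/\delta)))$, while the extra factor on the right is only $\exp(O(t\delta))$. The logarithm separating these two quantities is what pays for the short orbits.

\medskip
\noindent\textbf{Notations.} Throughout, $q$ is a prime power, $\F=\F_q$, and logarithms are natural. The \emph{weight} $\wt(x)$ of a word $x$ is the size of its support. A \emph{linear code} of length $n$ is a subspace of $\F^n$, and its \emph{minimum distance} is the least weight of a non-zero codeword. An \emph{information set} is a set of coordinates onto which the code projects bijectively. We write
\[
\vol_q(n,d)=\sum_{i=0}^d\binom ni(q-1)^i
\]
for the volume of a Hamming ball of radius $d$. For a linear code $Y$ we put $M(Y,z)=W(Y,z)/|Y|$, the mean of $z^{\wt(y)}$ over $y\in Y$. Boldface letters denote random objects.

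\section{Applications}

\subsection{Linear codes beyond the sphere-covering bound}

Let $A^{\rm lin}_q(n,d)$ be the largest size of a linear code in $\F^n$ with minimum distance at least $d$. The bound of Gilbert~\cite{Gil52} and Varshamov~\cite{Var57} gives
\[
A^{\rm lin}_q(n,d+1)\ge \frac{q^n}{\vol_q(n,d)}.
\]
How far this is from the truth when $d$ is proportional to $n$ is a central question of coding theory. Over large square fields, the algebraic geometry codes of Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ82} do exponentially better, for $d/n$ in an interval bounded away from $0$. For binary codes, and over any fixed field when $d/n$ is a small constant, only polynomial gains are known.

For general codes, Jiang and Vardy~\cite{JV04} gained a factor of order $n$ in the binary case, and Vu and Wu~\cite{VW05} did so for all alphabets. Kim, Liu and Tran~\cite{KLT} derived these results, and their analogues in several other metric spaces, from the exponential decay of the intersection volume of balls. These proofs find a large independent set in a locally sparse graph. They gain the logarithm of the degree, which is $O(n)$, and they do not produce linear codes.

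Progress on linear codes has been slower. Gaborit and Z\'emor~\cite{GZ08} gained a factor of order $n$ for binary codes of rate $1/2$ and special lengths, using double circulant codes. Hao, Huang, Livshyts and Tikhomirov~\cite{HHLT22} gained $\sqrt n$ at every fixed relative distance. Very recently, Yuan and Zhu~\cite{YZ26a} reached a factor of order $n$ over every finite field. Saglam~\cite{Sag26} obtained the same factor for binary codes in a wider range of distances, and Yuan and Zhu~\cite{YZ26b} constructed such binary codes in subexponential time.

Our main result nearly squares this gain at high rates.

\begin{theorem}\label{thm:main}
For every prime power $q$ and every $\eps>0$ there exists $\delta_0>0$ such that the following holds for all sufficiently large $n$. If $d$ is an integer with $n^{1-\delta_0}\le d\le \delta_0 n$, then
\[
A^{\rm lin}_q(n,d+1)\ge n^{2-\eps}\cdot\frac{q^n}{\vol_q(n,d)}.
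\]
\end{theorem}

In particular, the theorem applies at every fixed relative distance in $(0,\delta_0]$, and it gives a gain of $n^{2-o(1)}$ whenever $d=o(n)$ and $d=n^{1-o(1)}$.

The exponent $2$ is a natural target. It is the exponent in Klartag's improvement~\cite{Kla25} of the Minkowski bound for lattice packings, whose proof uses continuous deformations that the Hamming space lacks. It is also where the following heuristic stops. A random linear code that is $K$ times larger than the Gilbert--Varshamov bound should have no light word with probability about $e^{-\Theta(K)}$, and there are only $q^{O(n^2)}$ linear codes.

\begin{remark}
Theorem~\ref{thm:main} does not cover all relative distances, and it does not change the asymptotic rate. Our $\delta_0$ is doubly exponentially small in $1/\eps$, and we have not tried to optimize it. We do not know whether the same gain holds for linear codes of every relative distance in $(0,1-1/q)$.
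\end{remark}

\subsubsection*{Outline of the proof}

Two mechanisms are known to give a factor $n$. The first, due to Gaborit and Z\'emor~\cite{GZ08}, is symmetry: in a code invariant under a group $G$, light words come in orbits, so a union bound saves a factor $|G|$. The second, due to Saglam~\cite{Sag26}, is that a single extra parity check removes any linearly independent set of light words.

To remove whole orbits at once, the extra check should be $G$-invariant. If $G$ acts freely on the coordinates, then the invariant checks form a space of dimension $n/|G|$, and the product of the two gains is again only $n$. (For lattices, combining the symmetries of Venkatesh~\cite{Ven13} with Klartag's method has given a further factor $\log\log n$; see~\cite{AGZ26}.)

We therefore let a group of order $n^{1-O(\eps)}$ act with three kinds of orbits.
\begin{itemize}
\item \emph{Regular orbits} contain most of the coordinates.
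\item \emph{Fixed points}, $n^{1-O(\eps)}$ in number, ensure that one invariant check can remove $n^{1-O(\eps)}$ orbits of light words.
\item \emph{Short orbits}, of size $n^{O(\eps)}$, cover about $8d$ coordinates. They give enough weight to the many $G$-invariant codewords.
\end{itemize}
The difficulty is that a word generating a proper quotient of the group algebra may vanish on almost all short orbits. By Theorem~\ref{thm:stability}, this matters only for words that are close to being fixed by a subgroup $H$. Small subgroups do no harm, since they have many orbits inside each short orbit. To handle large ones, we take a random nilpotent group, as in the work of Ol'shanskii~\cite{Ols78}, in which every large subgroup meets a central subgroup $Z$ of bounded order. We then put extra checks on the $Z$-invariant part of the code. Extra checks on the non-faithful part of a code, together with a strict form of~\eqref{eq:piret} for certain cyclic codes of length $3^j$, also appear in~\cite{YZ26b}.

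\subsection{Colorings and constant-weight codes}

Let $\chi_q(n,d)$ be the least number of colors needed to color $\F^n$ so that distinct words at distance at most $d$ receive different colors. For fixed $d/n\in(0,1-1/q)$, local sparsity~\cite{KLT,VW05} and a theorem of Alon, Krivelevich and Sudakov~\cite{AKS99} give $\chi_q(n,d)=O(\vol_q(n,d)/n)$. A linear code colors the space by its cosets, so we get the following.

\begin{corollary}\label{cor:color}
Under the assumptions of Theorem~\ref{thm:main}, $\chi_q(n,d)\le \vol_q(n,d)/n^{2-\eps}$.
\end{corollary}

Let $A(n,d,w)$ be the largest size of a set of binary words of length $n$ and weight $w$ with pairwise Hamming distances at least $2d$, and let $V_w(n,d)=\sum_{i\le d}\binom wi\binom{n-w}i$. Levenshtein~\cite{Lev71} proved that $A(n,d+1,w)\ge\binom nw/V_w(n,d)$, and Kim, Liu and Tran~\cite{KLT} improved this by a factor of order $n$. For balanced words and small distances we can do better.

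\begin{corollary}\label{cor:cw}
For every $\eps>0$ there exists $\alpha_0>0$ such that, for every fixed $\alpha\in(0,\alpha_0]$, all large even $n$ and $d=\lfloor\alpha n\rfloor$,
\[
A(n,d+1,n/2)\ge n^{3/2-\eps}\cdot\frac{\binom n{n/2}}{V_{n/2}(n,d)}.
\]
\end{corollary}

\noindent\textbf{Organization.} Section~\ref{sec:stability} contains the proof of Theorem~\ref{thm:stability}, and Section~\ref{sec:tools} collects the algebraic tools. In Section~\ref{sec:random} we define the random code and show that all its light words generate free modules. Section~\ref{sec:GV} removes these words and proves Theorem~\ref{thm:main} and its corollaries.

\section{Proof of Theorem~\ref{thm:stability}}\label{sec:stability}

We look for many coordinates, each of which involves two fresh information symbols. If there are many, the weight enumerator drops. If there are few, the code is nearly spanned by words with disjoint supports, and symmetry forces most of these supports to be cosets.

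\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Let $\kappa=\dim U$ and fix an information set $B\subseteq G$. There is a $G\times B$ matrix $\Gamma$ with $x_g=\sum_{b\in B}\Gamma_{g,b}x_b$ for all $x\in U$ and $g\in G$. Choose $T\subseteq G\setminus B$ and disjoint $B_1,B_2\subseteq B$, all three of the same size $t$, such that the submatrices $\Gamma_i=\Gamma[T,B_i]$ are invertible for $i=1,2$, and such that $t\ge0$ is as large as possible. Put $B'=B\setminus(B_1\cup B_2)$ and $\kappa'=|B'|=\kappa-2t$.

\begin{claim}
Property {\rm (S2)} holds.
\end{claim}

\begin{poc}
Give mass $1$ to each element of $B'$, mass $1/2$ to each element of $T\cup B_1\cup B_2$, and mass $0$ to the rest of $G$. Let $\omega(x)$ be the mass of the support of $x$. The total mass is $\kappa-t/2$, so the mean of $\omega(xg)$ over $g\in G$ is $\wt(x)(\kappa-t/2)/|G|$. By convexity and the invariance of $U$,
\[
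W\big(U,z^{(\kappa-t/2)/|G|}\big)\le\sum_{x\in U}\frac1{|G|}\sum_{g\in G}z^{\omega(xg)}=\sum_{x\in U}z^{\omega(x)}.
\]
Define $F(a)=z^{\wt(a)/2}$ for $a\in\F^t$. The words with a given restriction $x'$ to $B'$ contribute $z^{\wt(x')}\Sigma$ to the last sum, where
\[
\Sigma=\sum_{a,b\in\F^t}F(a)F(b)F(\Gamma_1a+\Gamma_2b+y)
\]
and $y\in\F^t$ depends on $x'$. The Fourier transform
\[
\widehat F(\xi)=\big(1+(q-1)\sqrt z\big)^{t-\wt(\xi)}\big(1-\sqrt z\big)^{\wt(\xi)}
\]
is non-negative. As $\Gamma_1$ and $\Gamma_2$ are invertible, Fourier inversion and H\"older's inequality give
\[
\Sigma\le q^{-t}\sum_{\xi}\widehat F(\Gamma_1^{\mathsf T}\xi)\widehat F(\Gamma_2^{\mathsf T}\xi)\widehat F(\xi)\le q^{-t}\sum_\xi\widehat F(\xi)^3=\sum_{a,b\in\F^t}F(a)F(b)F(a+b).
\]
The right side equals $\big(1+3(q-1)z+(q-1)(q-2)z^{3/2}\big)^t\le e^{q^2zt}$. Summing over $x'$ gives a further factor $(1+(q-1)z)^{\kappa'}$, and $\kappa'\le\kappa$.
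\end{poc}

Call a subspace \emph{split} if it has a basis of words with pairwise disjoint supports. Equivalently, it is the solution space of homogeneous linear equations, each involving at most two coordinates. (To see that such a space is split, join two coordinates when they occur in a common equation. On each connected component, the solution space has dimension at most one.) In particular, the intersection of two split subspaces is split.

\begin{claim}\label{cl:split}
There is a split subspace $D$ with $\dim D=\kappa'$ and $\dist(U,D)\le4t$.
\end{claim}

\begin{poc}
Let $U_0$ consist of the words of $U$ that vanish on $T\cup B_1\cup B_2$, so that $\dim U_0\ge\kappa-3t$. Fix $g\notin B\cup T$. For $i=1,2$, subtract from row $g$ of $\Gamma$ a combination of the rows indexed by $T$ to obtain a vector $\gamma_i\in\F^B$ that vanishes on $B_i$. Then $x_g=\sum_{b\in B'}\gamma_i(b)x_b$ for all $x\in U_0$ and $i=1,2$.

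If there were distinct $b_1,b_2\in B'$ with $\gamma_1(b_1)\ne0$ and $\gamma_2(b_2)\ne0$, we could add $g,b_1,b_2$ to $T,B_1,B_2$ respectively, contradicting the maximality of $t$. So one of $\gamma_1,\gamma_2$ has at most one non-zero entry in $B'$.

It follows that, on $U_0$, every coordinate is either zero or a fixed multiple of a single $x_b$ with $b\in B'$. Hence there are non-zero words $f_b$, $b\in B'$, with disjoint supports such that $x=\sum_{b\in B'}x_bf_b$ for all $x\in U_0$. Their span $D$ contains $U_0$, and so $\dist(U,D)\le\kappa+\kappa'-2(\kappa-3t)=4t$.
\end{poc}

Let $\Pi$ be the set of the $\kappa'$ lines $\F f_b$. The group $G$ acts on the lines of $\F^G$ by right translation.

\begin{claim}\label{cl:lines}
For every $g\in G$, $|\Pi\cap\Pi g|\ge\kappa'-12t$.
\end{claim}

\begin{poc}
As $Ug=U$, we have $\dist(D,Dg)\le8t$, that is, $\dim(D\cap Dg)\ge\kappa'-4t$. Take a basis of $D\cap Dg$ with disjoint supports. Each of its members is a combination of some of the $f_b$, and different members use disjoint sets of indices $b$. So at most $4t$ members use more than one index. The same holds with the words $f_bg$ in place of $f_b$. Each of the remaining members spans a line of $\Pi\cap\Pi g$.
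\end{poc}

If $\kappa'\le24t$, then $\dim U\le26t$ and we take $U^*=\{0\}$. So assume that $\kappa'>24t$. For $\lambda\in\Pi$, let $p(\lambda)$ be the proportion of $g\in G$ with $\lambda g\in\Pi$; this is also the proportion of the orbit of $\lambda$ that lies in $\Pi$. By Claim~\ref{cl:lines},
\begin{equation}\label{eq:p}
\sum_{\lambda\in\Pi}\big(1-p(\lambda)\big)\le12t.
\end{equation}

Let $J$ be the stabilizer of $\lambda=\F f\in\Pi$. It acts on $\lambda$ through a homomorphism $J\to\F^\times$, which is trivial because $\gcd(|G|,q-1)=1$. Thus $f$ is constant on left cosets of $J$, and its support is a union of some number $j\ge1$ of them. The orbit of $\lambda$ has $p(\lambda)|G|/|J|$ members in $\Pi$. Their supports are disjoint and cover $jp(\lambda)|G|$ coordinates. Consequently, all the lines $\lambda\in\Pi$ with $p(\lambda)>1/2$ have $j=1$ and lie in a single orbit $O$.

By~\eqref{eq:p}, such lines exist, and their common value $p$ satisfies $p\ge1-12t/\kappa'>1/2$. One line of $O$ is spanned by the indicator of a coset $yJ$. Hence $O$ consists of the lines spanned by the indicators of the right cosets of $H=yJy^{-1}$, and these indicators form a basis of $U_H$. Finally, $|\Pi\setminus O|\le24t$ by~\eqref{eq:p}, and $|O\setminus\Pi|=\frac{1-p}p|O\cap\Pi|\le24t$. Therefore $\dist(D,U_H)\le48t$, and (S1) follows from Claim~\ref{cl:split}.
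\end{proof}

\section{Algebraic tools}\label{sec:tools}

\subsection{Weight enumerators}

For a linear code $Y\subseteq\F^n$, the MacWilliams identity~\cite[Chapter~5]{MS77} reads
\begin{equation}\label{eq:mw}
M(Y,z)=\Big(\frac{1+(q-1)z}q\Big)^n\sum_{\xi\in Y^\perp}\Big(\frac{1-z}{1+(q-1)z}\Big)^{\wt(\xi)}.
\end{equation}

\begin{lemma}\label{lem:M}
Let $Y\subseteq Y'$ be linear codes, and let $0<z\le1$. Then
\begin{itemize}
\item[\rm(i)] $M(Y',z)\le M(Y,z)\le \frac{|Y'|}{|Y|}M(Y',z)$;
\item[\rm(ii)] $M(Y,z^\theta)\le M(Y,z)^\theta$ for $0\le\theta\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
The first inequality in (i) follows from~\eqref{eq:mw}, and the second from $W(Y,z)\le W(Y',z)$. Part (ii) is Jensen's inequality.
\end{proof}

\subsection{Groups and modules}

The next lemma is a version of Ol'shanskii's construction~\cite{Ols78}.

\begin{lemma}\label{lem:group}
Let $\ell$ be a prime, let $k,b\ge1$ and put $m=\ell^b$. There is a group $G$ with a central subgroup $Z$ of order $\ell^{4k}$ such that $G/Z\cong(\F_m^k,+)$, and every subgroup $H$ with $H\cap Z=\{1\}$ has order at most $\ell\sqrt m$.
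\end{lemma}

\begin{proof}
Let $A=\F_\ell^{kb}$ and $Z=\F_\ell^{4k}$. Given a bilinear map $\beta\colon A\times A\to Z$, make $A\times Z$ into a group by $(x,y)(x',y')=(x+x',y+y'+\beta(x,x'))$. A subgroup meeting $Z$ trivially embeds in $A$. It is therefore abelian, so $\beta$ is symmetric on its image in $A$.

Choose $\bm\beta$ uniformly at random and let $j=\lfloor b/2\rfloor+2$. There are at most $\ell^{kbj}$ subspaces of $A$ of dimension $j$, and $\bm\beta$ is symmetric on a given one with probability $\ell^{-2kj(j-1)}$. Since $2(j-1)>b$, some $\beta$ is symmetric on none of them.
\end{proof}

For the rest of this subsection, $G$ is a group of order coprime to $q$ and $R=\F[G]$. By Maschke's theorem, $R$ is semisimple. Group codes are exactly the right ideals of $R$, and each has the form $U=\se R$ for an idempotent $\se$. All modules are finite left $R$-modules, and $\F$ also denotes the trivial module. For a module $X$, the subspace $UX$ equals $\se X$. Note that $UR=U$ and $U(X\oplus X')=UX\oplus UX'$.

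For $H\le G$, put $\se_H=|H|^{-1}\sum_{h\in H}h$. Then $U_H=\se_HR$, and $U_HX$ is the space $X^H$ of $H$-invariant vectors. We write $\iota(U)=\dim U\F$. This equals $1$ if $\se_G\in U$, and $0$ otherwise.

For a vector $v$ in a module, let $\Ann(v)=\{a\in R:av=0\}$. The \emph{type} of $v$ is the right ideal $\{b\in R:\Ann(v)b=0\}$. Only the zero vector has type $\{0\}$. We call $v$ \emph{free} if its type is $R$, that is, if $\Ann(v)=\{0\}$. The $G$-orbit of a free vector consists of $|G|$ free vectors.

\begin{lemma}\label{lem:modules}
\begin{itemize}
\item[\rm(i)] Let $V,Q$ be modules and let $v\in V$ have type $U$. Then $v\in UV$. If $\bm\Phi$ is uniform in $\Hom_R(V,Q)$, then $\bm\Phi(v)$ is uniform in $UQ$.
\item[\rm(ii)] For each $j\ge0$, there are at most $(2q|G|)^j$ right ideals of dimension $j$, and at most $(2q|G|)^j$ of codimension $j$.
\end{itemize}
\end{lemma}

\begin{proof}
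(i) Write $\Ann(v)=R(1-\se)$ with $\se$ idempotent. Then $U=\se R$ and $v=\se v$. The homomorphisms $Rv\to Q$ send $v$ to exactly the elements of $\se Q$, and all of them extend to $V$ because $Rv$ is a direct summand. So $\Phi\mapsto\Phi(v)$ is a linear map onto $UQ$.

(ii) The algebra $R$ is a product of at most $|G|$ matrix algebras over extensions of $\F$. In the algebra of $a\times a$ matrices over $\F_{q^c}$, there are at most $q^{ac}$ minimal right ideals, each of dimension $ac$. So $R$ has at most $|G|q^i$ minimal right ideals of dimension $i$. A right ideal of dimension $j$ is a direct sum of minimal ones, and $j$ has at most $2^j$ compositions. This gives the first bound. The same bound holds for left ideals, and taking annihilators is a bijection from right ideals of codimension $j$ to left ideals of dimension $j$.
\end{proof}

\subsection{One more parity check}

The following lemma is an abstract form of Saglam's argument~\cite{Sag26}. Its hypothesis plays the role of the small intersection condition in~\cite{KLT}.

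\begin{lemma}\label{lem:check}
Let $X,Y$ be finite vector spaces over $\F$, and let $S\subseteq X\setminus\{0\}$ be closed under multiplication by non-zero scalars. Suppose that for every $x\in X$, at most $\eta|S|^2$ pairs $(y,y')\in S^2$ satisfy $x+y+y'\in S$. Let $\bm\Psi\colon X\to Y$ be a uniformly random linear map. Then, with probability at least $1-\eta e^{|S|/|Y|}$, some linear functional on $X$ has no zero on $S\cap\ker\bm\Psi$.
\end{lemma}

\begin{proof}
Call a subset of $S$ \emph{bad} if it is linearly independent, has at least two elements, and its sum lies in $S$. By the hypothesis, there are at most $\eta|S|^j/j!$ bad sets of size $j$. Each lies in $\ker\bm\Psi$ with probability $|Y|^{-j}$. So with probability at least $1-\eta e^{|S|/|Y|}$, the kernel contains no bad set.

In that case, take a maximal linearly independent subset $I$ of $S\cap\ker\bm\Psi$. If an element of $S\cap\ker\bm\Psi$ were a combination of members of $I$ with at least two non-zero terms, these terms would form a bad set. So every element is a non-zero multiple of a member of $I$, and any functional equal to $1$ on $I$ will do.
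\end{proof}

\section{A random code with three kinds of orbits}\label{sec:random}

\subsection{The construction}

Fix $q$ and $\eps$. Let $\ell$ be the least prime not dividing $q(q-1)$, let $k=\max\{2,\lceil5/\eps\rceil\}$, and put $\zeta=\ell^{4k}$. In this section and the next, implied constants depend only on $q$ and $k$. We take $\delta_0\le1/100$ sufficiently small in terms of $q$ and $k$, and then $n$ sufficiently large.

Let $m$ be the largest power of $\ell$ with $m^{k+2}\le n$. Let $d$ be as in Theorem~\ref{thm:main} and put $\delta=d/n$. We may assume $\delta_0\le\frac1{6(k+2)}$, so that
\[
n=\Theta(m^{k+2})\qquad\text{and}\qquad m^{-1/5}\le\delta\le\delta_0.
\]
Set
\[
z_0=\frac{\delta}{(q-1)(1-\delta)},\qquad L=\log\frac1{z_0},\qquad \phi=\log\big(1+(q-1)z_0\big),\qquad \Lambda=\log q-\phi.
\]
Note that $z_0=O(\delta)$, and that we can make $L$ as large as we wish by decreasing $\delta_0$. With $h=\phi+\delta L$, the usual entropy estimate reads
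\begin{equation}\label{eq:vol}
e^{hn}/(n+1)\le\vol_q(n,d)\le e^{hn}.
\end{equation}

Let $G$ and $Z$ be given by Lemma~\ref{lem:group}. Write $A=G/Z=\F_m^k$ and $R=\F[G]$. The order $|G|=\zeta m^k$ is coprime to $q(q-1)$.

\subsubsection*{The coordinates}
Put
\[
N=\Big\lfloor\frac{n-8d-m^k}{|G|}\Big\rfloor,\qquad r=\Big\lfloor\frac{n-N|G|-m^k}m\Big\rfloor,\qquad s=n-N|G|-rm,\qquad n'=rm+s.
\]
Then
\begin{equation}\label{eq:sizes}
N=\Theta(m^2),\qquad r=(8+o(1))\frac dm=\Theta(\delta m^{k+1}),\qquad m^k\le s<m^k+m,\qquad \frac{n'}{|G|}\le9\delta N.
\end{equation}
The space $A$ has $P=(m^k-1)/(m-1)$ hyperplanes over $\F_m$, and $r/P=\Theta(\delta N)$ tends to infinity. Choose a list $K_1,\dots,K_r$ of hyperplanes in which each one appears $\lfloor r/P\rfloor$ or $\lceil r/P\rceil$ times. We identify $\F^n$ with the permutation module
\[
V=R^N\oplus V',\qquad\text{where}\quad V'=V_{\rm sh}\oplus\F^s\quad\text{and}\quad V_{\rm sh}=\bigoplus_{i=1}^r\F[A/K_i].
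\]
Thus $G$ has $N$ regular orbits, $r$ short orbits of size $m$, and $s$ fixed points.

Every non-trivial character of $A$ is trivial on exactly one hyperplane. Hence the sum of the modules $\F[A/K]$ over all hyperplanes $K$ is isomorphic to $\F[A]\oplus\F^{P-1}$. Since $\F[A]\cong R\se_Z$ is a summand of $R$, it follows that
\begin{equation}\label{eq:mult}
\dim UV_{\rm sh}\le\lceil r/P\rceil\dim U=O(\delta N\dim U)\qquad\text{for every right ideal $U$ with }\iota(U)=0.
\end{equation}

\subsubsection*{The checks}
Let $\rho$ be the least integer for which $K_0:=\vol_q(n,d)/q^\rho$ is at most $\delta s|G|/40$. By minimality and~\eqref{eq:vol},
\begin{equation}\label{eq:K}
K_0=\Theta(\delta m^{2k})\qquad\text{and}\qquad\rho\log q=hn+O(\log n).
\end{equation}
Put $N_2=\lceil10\delta\zeta N\rceil$, and choose integers $N_1$ and $\tau$ with
\begin{equation}\label{eq:rho}
n'+N_1|G|+N_2|A|-\tau=\rho,\qquad s\le\tau<s+|G|.
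\end{equation}
We have $n'+N_2|A|\le20d$ and $hn\ge Ld$, so $N_1\ge0$. Moreover, $\tau=O(m^k)=o(r)$, and $V_{\rm sh}$ has $r$ trivial summands. So there is a module $Q$, of dimension $\rho$, such that
\begin{equation}\label{eq:Q}
Q\oplus\F^\tau\cong V'\oplus R^{N_1}\oplus\F[A]^{N_2}.
\end{equation}
Let $\bm\Phi$ be uniform in $\Hom_R(V,Q)$. Our random code is $\ker\bm\Phi$. We call a word of $V$ \emph{light} if its weight lies between $1$ and $d$.

\subsection{Light words are free}

We first estimate the contribution of the short orbits for a subgroup that avoids $Z$. Let $U_H^\circ=(\se_H-\se_G)R$ be the set of words in $U_H$ with coordinate sum zero.

\begin{lemma}\label{lem:short}
If $H\le G$ and $H\cap Z=\{1\}$, then
\[
\log M\big(U_H^\circ V_{\rm sh},z_0^{1/|H|}\big)\le-\frac1{|H|}\Big(rm\Lambda+\frac r8\cdot 1_{H\ne\{1\}}\Big)+o(1),
\]
where the error term is uniform in $H$.
\end{lemma}

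\begin{proof}
For $j\ge1$, put $\Lambda_j=-j\log\frac{1+(q-1)z_0^{1/j}}q$. Then $\Lambda_1=\Lambda$, and $\Lambda_j$ is non-decreasing in $j$ by Jensen's inequality. Also, $\Lambda_2-\Lambda_1$ tends to $\log q$ as $z_0\to0$. So $\Lambda_j\ge\Lambda+1/2$ for all $j\ge2$.

The group $H$ acts on the short orbit $A/K_i$ by translations. Let $j=j_i$ be the order of the kernel of this action. Then $H$ has $mj/|H|\ge\sqrt m/\ell$ orbits on $A/K_i$, each of size $|H|/j$. The space $U_H^\circ\F[A/K_i]$ consists of the $H$-invariant words with sum zero. It is thus obtained from the sum-zero code of length $mj/|H|$ by repeating each symbol $|H|/j$ times. Apply~\eqref{eq:mw} to this sum-zero code at the point $z_0^{1/j}\ge z_0$. We get
\[
M\big(U_H^\circ\F[A/K_i],z_0^{1/|H|}\big)\le e^{-m\Lambda_{j}/|H|}\Big(1+q(1-z_0)^{\sqrt m/\ell}\Big).
\]
Now multiply over $i$. As $z_0\sqrt m=\Omega(m^{3/10})$, the product of the last factors is $1+o(1)$.

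It remains to show that $j_i\ge2$ for at least $r/(4m)$ indices $i$ when $H\ne\{1\}$. A non-identity element of $H$ has non-zero image in $A$. This image lies in $(m^{k-1}-1)/(m-1)\ge P/(2m)$ hyperplanes, and each of them appears in our list at least $r/(2P)$ times.
\end{proof}

The next lemma is where Theorem~\ref{thm:stability} is used.

\begin{lemma}\label{lem:free}
With probability $1-o(1)$, every light word in $\ker\bm\Phi$ is free.
\end{lemma}

\begin{proof}
For a right ideal $U\ne\{0\},R$, let $E(U)$ be the expected number of light words of type $U$ in $\ker\bm\Phi$. We show that $\sum_UE(U)=o(1)$.

Fix $U$, and take $t$ and $U^*$ from Theorem~\ref{thm:stability}. Write
\[
\kappa=\dim U,\qquad\iota=\iota(U),\qquad u=\frac{\kappa}{|G|},\qquad u'=\frac{\kappa-t/2}{|G|},\qquad z=z_0^{u'},
\]
and define
\[
\Delta(U)=\dim U\F[A]-\frac{\dim U}\zeta,\qquad \mu=\inf_{\theta\ge0}\Big(\theta d+\log M\big(UV',ze^{-\theta}\big)\Big).
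\]
The space $U\F[A]$ is the image of $U$ under the linear map $x\mapsto x\se_Z$. So (S1) gives
\begin{equation}\label{eq:Delta}
\Delta(U)=\Delta(U^*)+O(t),\qquad\text{while}\qquad\Delta(U_H)=\frac{|G|}{|HZ|}-\frac{|G|}{|H|\zeta}=\big(|H\cap Z|-1\big)\frac{\dim U_H}\zeta.
\end{equation}

\begin{claim}\label{cl:E}
We have
\[
\log E(U)\le-\tfrac12L\delta Nt+un'\Lambda+\mu-N_2\Delta(U)\log q+\tau(\iota-u)\log q+O(\delta Nt+\log n).
\]
\end{claim}

\begin{poc}
By Lemma~\ref{lem:modules}(i), $E(U)$ is at most the number of words of weight at most $d$ in $UV=U^N\oplus UV'$, divided by $|UQ|$. For $0<y\le z$, this number is at most $y^{-d}W(U,z)^NW(UV',y)$. Optimizing over $y=ze^{-\theta}$ yields
\[
\log E(U)\le dLu'+N\log W(U,z)+\mu-(\dim UQ-\dim UV')\log q.
\]
Since $d/|G|\ge\delta N$, we have $dLu'\le u\delta Ln-\frac12L\delta Nt$. By (S2),
\[
N\log W(U,z)\le N\kappa\phi+q^2z_0Nt=u(n-n')\phi+O(\delta Nt).
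\]
By~\eqref{eq:Q} and~\eqref{eq:rho},
\[
\dim UQ-\dim UV'=N_1\kappa+N_2\dim U\F[A]-\tau\iota=u(\rho-n')+N_2\Delta(U)-\tau(\iota-u).
\]
Finally, $\rho\log q=(\phi+\delta L)n+O(\log n)$ by~\eqref{eq:K}. When we combine these estimates, the terms $u\delta Ln$ and $un\phi$ cancel, and the claim follows.
\end{poc}

In each case below, all the terms $O(\delta Nt)$ together are at most $\frac14L\delta Nt$, by our choice of $\delta_0$. We also use that $\delta N=\Omega(m^{9/5})$ is much larger than $\log n$.

\medskip
\noindent\emph{Case 1: $U^*=\{0\}$, or $U^*=U_H$ with $H\cap Z\ne\{1\}$.}

By~\eqref{eq:Delta}, $\Delta(U^*)\ge\dim U^*/\zeta$, and so $\Delta(U)\ge\kappa/\zeta-O(t)$. Together with~\eqref{eq:sizes} and the choice of $N_2$, this gives
\[
un'\Lambda-N_2\Delta(U)\log q\le(9\delta N\kappa-10\delta N\kappa)\log q+O(\delta Nt).
\]
Next we check that $\mu+\tau(\iota-u)\log q\le0$. If $\iota=0$, this follows by taking $\theta=0$. If $\iota=1$, then $UV'$ contains every word of $V_{\rm sh}$ that is constant on each short orbit. Taking $\theta=1/m$ and using Lemma~\ref{lem:M}(i), we get
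\[
\mu\le\frac dm+r\log\frac{1+(q-1)e^{-1}}q\le\frac dm-\frac r3\le-\frac r5,
\]
which suffices as $\tau=o(r)$. Claim~\ref{cl:E} now gives $E(U)\le e^{-\delta N\kappa/2}$. By Lemma~\ref{lem:modules}(ii), the ideals in this case contribute at most
\[
\sum_{\kappa\ge1}\big(2q|G|e^{-\delta N/2}\big)^\kappa=o(1).
\]

\noindent\emph{Case 2: $U^*=U_H$ with $H\cap Z=\{1\}$.}

Here $\Delta(U)=O(t)$ by~\eqref{eq:Delta}, so $N_2\Delta(U)=O(\delta Nt)$. We bound $\mu$ by taking $\theta=0$.

Write $U_H^\circ=(U\cap U_H^\circ)\oplus U'$ with a right ideal $U'$. Then $\iota(U')=0$ and $\dim U'\le\dist(U,U_H)\le52t$. By~\eqref{eq:mult}, the space $(U\cap U_H^\circ)V_{\rm sh}$ has codimension $O(\delta Nt)$ in $U_H^\circ V_{\rm sh}$. It is also contained in $UV_{\rm sh}$. So the two inequalities in Lemma~\ref{lem:M}(i) give
\[
\log M(UV_{\rm sh},z)\le\log M(U_H^\circ V_{\rm sh},z)+O(\delta Nt).
\]
Put $\bar u=\min\{u',1/|H|\}$. By (S1), both $u$ and $1/|H|$ equal $\bar u+O(t/|G|)$. Since $z\le z_0^{\bar u}$, Lemmas~\ref{lem:M}(ii) and~\ref{lem:short} give
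\begin{align*}
\log M(U_H^\circ V_{\rm sh},z)&\le-\bar u\Big(rm\Lambda+\frac r8\cdot1_{H\ne\{1\}}\Big)+o(1)\\
&\le-urm\Lambda-\frac r{8|H|}\cdot1_{H\ne\{1\}}+O(\delta Nt)+o(1),
\end{align*}
where we used $rm/|G|\le9\delta N$. For the fixed points, Lemma~\ref{lem:M}(ii) gives
\[
\log M(U\F^s,z)\le-\iota u's\Lambda=-\iota us\Lambda+O(t).
\]
Adding up, we obtain
\[
un'\Lambda+\mu\le(1-\iota)us\Lambda-\frac r{8|H|}\cdot1_{H\ne\{1\}}+O(\delta Nt)+o(1).
\]
Consider the quantity $(1-\iota)us\Lambda+\tau(\iota-u)\log q$. If $\iota=0$, it is at most $0$, because $\tau\ge s$ and $\Lambda\le\log q$. If $\iota=1$, it is $O(|G|-\kappa)$, because $\tau=O(|G|)$. Hence Claim~\ref{cl:E} gives
\begin{equation}\label{eq:case2}
\log E(U)\le-\tfrac14L\delta Nt-\frac r{8|H|}\cdot1_{H\ne\{1\}}+O\big(|G|-\kappa+\log n\big).
\end{equation}

Suppose first that $H=\{1\}$. Then $U^*=R$, so the codimension $j=|G|-\kappa\ge1$ of $U$ is at most $52t$. Thus~\eqref{eq:case2} gives $E(U)\le e^{-\Omega(\delta Nj)}$. By Lemma~\ref{lem:modules}(ii), these ideals contribute $o(1)$.

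Suppose finally that $H\ne\{1\}$. Since $|H|\le\ell\sqrt m$, we have $r/|H|=\Omega(\delta m^{k+1/2})=\Omega(m^{k+3/10})$. Thus~\eqref{eq:case2} gives $E(U)\le\exp(-\Omega(m^{k+3/10}))$. By Lemma~\ref{lem:modules}(ii), there are only $\exp(O(m^k\log m))$ right ideals in total, so these also contribute $o(1)$.
\end{proof}

\section{Improvement on the Gilbert--Varshamov bound}\label{sec:GV}

The code $\ker\bm\Phi$ has at most $K_0$ free light words on average, and they fall into orbits of size $|G|$. We remove all of them with one invariant parity check. The hypothesis of Lemma~\ref{lem:check} will be verified on the fixed coordinates alone, so no higher moments of the random code are needed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the notation of Section~\ref{sec:random}. For $v\in V$, let $\bar v\in\F^s$ be its restriction to the fixed coordinates. Call $v$ \emph{typical} if $0.9\delta s\le\wt(\bar v)\le1.1\delta s$. By a \emph{$p$-random} word we mean one with independent entries, each equal to $0$ with probability $1-p$ and uniform in $\F^\times$ otherwise.

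\begin{claim}\label{cl:typical}
With probability $1-o(1)$, every light word in $\ker\bm\Phi$ is free and typical.
\end{claim}

\begin{poc}
A $\delta$-random word of length $n$ equals any given light word with probability at least $(1-\delta)^nz_0^d=e^{-hn}$. By Chernoff's bound, it fails to be typical with probability $e^{-\Omega(\delta s)}$. So by~\eqref{eq:vol}, at most $(n+1)e^{-\Omega(\delta s)}\vol_q(n,d)$ light words are not typical. A free word lies in $\ker\bm\Phi$ with probability $q^{-\rho}$. Hence the expected number of free light words in $\ker\bm\Phi$ that are not typical is at most $(n+1)K_0e^{-\Omega(\delta s)}=o(1)$. Now apply Lemma~\ref{lem:free}.
\end{poc}

As $\se_G$ is a central idempotent, $\bm\Phi$ is the direct sum of two independent maps: a uniformly random linear map $\bm\Psi\colon V^G\to Q^G$, and a homomorphism $\bm\Phi'\colon(1-\se_G)V\to(1-\se_G)Q$. Define
\[
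\bm\cB=\big\{v\in V: v\text{ is light, free and typical, and }\bm\Phi'((1-\se_G)v)=0\big\},\qquad \bm S=\se_G\bm\cB\subseteq V^G.
\]
Both sets depend only on $\bm\Phi'$. Multiplication by $\se_G$ does not change the fixed coordinates, so all the words in $\bm S$ are typical, and in particular non-zero. The set $\bm S$ is also closed under non-zero scalars.

For a free word $v$, the image $\bm\Phi(v)$ is uniform in $Q$. Hence $\E|\bm\cB|\le\vol_q(n,d)|Q^G|/|Q|=K_0|Q^G|$. The set $\bm\cB$ is a union of $G$-orbits of size $|G|$, and $v\mapsto\se_Gv$ is constant on each orbit. So by Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:S}
\frac{|\bm S|}{|Q^G|}\le\frac{2K_0}{|G|}\le\frac{\delta s}{20}.
\end{equation}

\begin{claim}\label{cl:spread}
For every outcome of $\bm\Phi'$, the resulting set $S$ satisfies the hypothesis of Lemma~\ref{lem:check} with $\eta=(s+1)^2e^{-\delta s/10}$.
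\end{claim}

\begin{poc}
We may assume that $S$ is non-empty. Take $v\in\cB$, and replace $\bar v$ by another word of the same weight. This changes neither $\wt(v)$ nor $(1-\se_G)v$. It does not change $\Ann(v)$ either, as all non-zero vectors of the trivial module $\F^s$ have the same annihilator. So $\cB$, and hence $S$, is closed under such replacements.

Let $\bm y,\bm y'$ be independent and uniform in $S$, and condition on the weights $ps$ and $p's$ of $\bar{\bm y}$ and $\bar{\bm y}'$. Then $p,p'\in[0.9\delta,1.1\delta]$, and $\bar{\bm y},\bar{\bm y}'$ are independent uniform words of these weights. A $p$-random word of length $s$ has weight exactly $ps$ with probability at least $1/(s+1)$. Therefore, for every $x\in V^G$, the conditional probability that $x+\bm y+\bm y'\in S$ is at most
\[
(s+1)^2\cdot\PP\big(\wt(\bar x+\bm a+\bm a')\le1.1\delta s\big),
\]
where $\bm a$ is $p$-random, $\bm a'$ is $p'$-random, and the two are independent.

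If $\bar x_i=0$, then the $i$-th entry of $\bar x+\bm a+\bm a'$ is non-zero with probability at least $p+p'-2pp'$. If $\bar x_i\ne0$, it is non-zero with probability at least $(1-p)(1-p')$. Both numbers are at least $1.7\delta$, and the entries are independent. By Chernoff's bound,
\[
\PP\big(\wt(\bar x+\bm a+\bm a')\le1.1\delta s\big)\le\exp\Big(-\frac{(0.6\delta s)^2}{2\cdot1.7\delta s}\Big)\le e^{-\delta s/10}.\qedhere
\]
\end{poc}

Condition on an outcome of $\bm\Phi'$ satisfying~\eqref{eq:S}. By Claim~\ref{cl:spread} and Lemma~\ref{lem:check}, with probability at least $1-(s+1)^2e^{-\delta s/20}=1-o(1)$, some linear functional $\psi$ on $V^G$ has no zero on $S\cap\ker\bm\Psi$. So with probability at least $1/2-o(1)$, such a functional exists and the conclusion of Claim~\ref{cl:typical} holds. Fix such $\Phi$ and $\psi$, and put
\[
\cC=\{v\in\ker\Phi:\psi(\se_Gv)=0\}.
\]
Every light word $v\in\ker\Phi$ lies in $\cB$ and has $\se_Gv\in S\cap\ker\Psi$, so it is not in $\cC$. Thus $\cC$ is a linear code of minimum distance at least $d+1$, and
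\[
|\cC|\ge q^{n-\rho-1}=\frac{K_0}q\cdot\frac{q^n}{\vol_q(n,d)}.
\]
Finally, by~\eqref{eq:K} we have $K_0/q=\Omega(m^{2k-1/5})$. Since $n=\Theta(m^{k+2})$ and $k\ge5/\eps$, this is at least $n^{2-5/(k+2)}\ge n^{2-\eps}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:color} and~\ref{cor:cw}]
For Corollary~\ref{cor:color}, color each word by its coset of the code given by Theorem~\ref{thm:main}.

For Corollary~\ref{cor:cw}, apply Theorem~\ref{thm:main} with $q=2$, with $\eps/2$ in place of $\eps$ and $2d$ in place of $d$, and let $\alpha_0=\delta_0/2$. Some coset of the resulting code contains at least $n^{2-\eps/2}\binom n{n/2}/\vol_2(n,2d)$ words of weight $n/2$. Their pairwise distances are even and larger than $2d$, hence at least $2(d+1)$. By Stirling's formula,
\[
\vol_2(n,2d)=O_\alpha(1)\cdot\binom n{2d}=O_\alpha(\sqrt n)\cdot\binom{n/2}d^2=O_\alpha(\sqrt n)\cdot V_{n/2}(n,d),
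\]
and the bound follows.
\end{proof}

\end{document}
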